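\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\E}{\mathbf E}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sX}{\mathsf X}
\newcommand{\sP}{\mathsf P}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}

\title{Local Law for Random Quantum Expanders of Fixed Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52, 81P45}
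\keywords{Local Law, Quantum Expander, Delocalization, Bulk Universality}

\begin{document}
\begin{abstract}
We consider Hastings' random quantum expander, the sum of the conjugations by a fixed number of $N\times N$ Haar unitaries and by their inverses. We prove the Kesten--McKay law in the bulk down to the optimal scale $N^{-2+\gamma}$ and show that every bulk eigenvector, viewed as a bipartite state, is almost maximally entangled. Our estimates also give GOE statistics at every fixed bulk energy. The main new tool is a self-improving bound on a resolvent-weighted covariance tensor along unitary Brownian motion.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The spectrum of a large Hermitian random matrix is described on short scales by two statements. The \emph{local law} says that the eigenvalue density is deterministic on all scales above the level spacing, and \emph{bulk universality} says that individual levels fluctuate as in the Gaussian ensembles. Such behaviour is expected even when a few random group elements act in a high-dimensional representation, see \cite{GJS} for numerical evidence in $SU(2)$. A basic example is the operator
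\begin{equation}\label{H}
H(\Psi)=\sum_{i=1}^d\big(U_i\Psi U_i^*+U_i^*\Psi U_i\big),\qquad \Psi\in\mathbb C^{N\times N},
\end{equation}
where $U_1,\dots,U_d$ are independent Haar unitaries and $d\ge2$ is fixed. The channel $H/2d$ is the \emph{random quantum expander} of Hastings \cite{Has}, the noncommutative counterpart of a random $2d$-regular graph. It has $N^2$ eigenvalues, with typical spacing $N^{-2}$.

Much is known about \eqref{H} on the global scale. Hastings \cite{Has} proved that the largest modulus of a nontrivial eigenvalue converges to the Ramanujan value $2\sqrt{2d-1}$. The empirical spectral measure converges to the Kesten--McKay law by asymptotic freeness; see \cite{LSY} for limit laws of other random self-adjoint channels. Strong convergence in tensor representations was established in \cite{BC} and made quantitative in \cite{MS,CGV}. These works rely on polynomial test functions of degree at most $N$. To our knowledge, no local law was available below the scale $1/N$, where a spectral window still contains about $N$ eigenvalues.

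The classical problem is now well understood. For random regular graphs of fixed degree the local law was proved in \cite{BHY,HY} and bulk universality in \cite{HHW,OAI}. There is also a general theory of correlated matrices with a flat covariance \cite{AEK} and of Kronecker matrices with coefficients of bounded dimension \cite{AEKN}, and bulk universality for noncomposite polynomials in Wigner matrices was obtained in \cite{GHW}. These results do not cover \eqref{H}, in which both tensor factors are large and are built from the same unitaries. A rank one change of $U_i$ changes $H$ by an operator of rank about $N$, so the usual expansions in minors lose their strength at the scale $1/N$.

In this paper we prove the local law for \eqref{H} throughout the bulk, down to the scale $N^{-2+\gamma}$, for every fixed $d\ge2$. It also holds in operator norm for the partial trace of the resolvent. This gives delocalization in the form appropriate to the model: the largest singular value of any normalized bulk eigenvector is at most $N^{-1/2+o(1)}$. We also obtain GOE statistics at every fixed bulk energy. We do not treat the spectral edges.

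For the proof we let the $U_i$ perform stationary Brownian motions and move the spectral parameter towards the real axis along a characteristic. This method was developed in \cite{HL,SW}, for unitary Brownian motion in \cite{AL,BF}, and for products of resolvents in \cite{CES}. In our model the noise driving $H$ has a highly structured covariance tensor $\cA$, and the equations for traces of products of resolvents do not close. We therefore follow the tensor itself, with each of its four indices restricted to a narrow spectral window. The restricted noise mixes the window, and this prevents the difference between $\cA$ and a mean field tensor from growing. The smallness of this difference, in turn, is the mixing property that we need.

Several ingredients come from earlier work. The estimates on the initial scale use the polynomial method of \cite{CGTV}, in the unitary form of \cite{MS,CGV}. The control of a crossing term by the norm of the covariance in \eqref{crossing} follows an idea of \cite{Tr,BBH}. Universality is deduced from the loop equation criterion of Bourgade and Huang \cite{BH}.

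The results are stated in Section \ref{s:main}. Section \ref{s:tensor} introduces the covariance tensor, and Section \ref{s:initial} estimates it on the initial scale. Section \ref{s:flow} is the core of the paper and proves the local law. The consequences are derived in Section \ref{s:cor}.

\section{Main results}\label{s:main}

Let $n=N^2$ and $k=2d-1$. We denote the eigenvalues of $H$ by $\lambda_1,\dots,\lambda_n$, and we let $\Psi_1,\dots,\Psi_n$ be corresponding orthogonal eigenvectors of Frobenius norm one. The resolvent is $G(z)=(H-z)^{-1}$. The Kesten--McKay density on $[-2\sqrt k,2\sqrt k]$ and its Stieltjes transform are
\[
\rho(x)=\frac{d\sqrt{4k-x^2}}{\pi(4d^2-x^2)},\qquad g(z)=\frac{d\sqrt{z^2-4k}-(d-1)z}{4d^2-z^2}.
\]
With $s(z)=4d-z^2/d$ we thus have
\begin{equation}\label{KM}
s(z)g(z)+(1-1/d)z=\sqrt{z^2-4k}.
\end{equation}

\subsection{Notations and conventions}
We write $\tr$ for the normalized trace on $\cH=\mathbb C^{N\times N}$ and equip $\cH$ with the scalar product $(\Psi,\Psi')=\tr\Psi^*\Psi'$. For an operator $Y$ on $\cH$, $\Tr Y$ is its trace and $\av Y=n^{-1}\Tr Y$. The operator norm is $\|\cdot\|$, and $\|\cdot\|_p$ is the unnormalized Schatten norm. A linear map $T$ on operators is regarded as an operator on the Hilbert--Schmidt space, which defines $\|T\|$ and $\|T\|_p$.

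Left and right multiplication by $u$ are denoted by $\ell(u)$ and $r(u)$. For a word $w$ in the free group on $d$ generators, $U_w$ is the corresponding product and $W_w=\ell(U_w)r(U_w^*)$. Thus $H=\sum_xW_x$, where $x$ runs over the $2d$ letters. The projection onto the identity matrix is $\Omega$. Matrix entries and transposes refer to an orthonormal basis of Hermitian matrices, so that $H$ is real symmetric and $\ell(u)^t=r(u)$. The partial traces $\sL Y,\sR Y\in\mathbb C^{N\times N}$ are defined by
\[
\tr(u\,\sL Y)=\av{\ell(u)Y},\qquad \tr(u\,\sR Y)=\av{r(u)Y}.
\]
They preserve positivity, and they agree on functions of $H$ because $\sR Y=\sL(Y^t)$. In particular
\begin{equation}\label{LG}
\av{G(z)}=\frac1n\sum_j\frac1{\lambda_j-z},\qquad \sL G(z)=\frac1N\sum_j\frac{\Psi_j\Psi_j^*}{\lambda_j-z}.
\end{equation}

We always assume that $N$ is large. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ if, for each $a>0$, $|X|\le N^aY$ with overwhelming probability, uniformly in the parameters. We write $X\lesssim Y$ if $|X|\le(\log N)^CY$. Constants may depend on $d$, on $\kappa$ and $\gamma$ below, and on a moment parameter $p$.

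\subsection{Local law}

\begin{theorem}[Local law in the bulk]\label{t:local}
Fix $d\ge2$ and $\kappa,\gamma>0$. Uniformly in $z=E+\ii\eta$ with $|E|\le2\sqrt k-\kappa$ and $N^{-2+\gamma}\le\eta\le1$,
\begin{equation}\label{local}
|\av{G(z)}-g(z)|\prec\frac1{N^2\eta}+N^{-1/600},\qquad
\|\sL G(z)-g(z)\|\prec N^{-\gamma/6}+N^{-1/1800}.
\end{equation}
\end{theorem}

By Lipschitz continuity these bounds hold for all such $z$ simultaneously. The range of $\eta$ and the term $1/N^2\eta$ are optimal up to factors $N^{o(1)}$. The other exponents are not meant to be sharp.

\subsection{Delocalization, rigidity and universality}

\begin{corollary}[Bulk delocalization]\label{c:deloc}
Fix $d\ge2$ and $\kappa,\gamma>0$. With overwhelming probability, for all $E,\eta$ as in Theorem \ref{t:local}, every $\Psi$ of Frobenius norm one in the spectral subspace of $[E-\eta,E+\eta]$ satisfies $\|\Psi\|^2\le CN\eta$. In particular,
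\[
\max\big\{\|\Psi_j\|:|\lambda_j|\le2\sqrt k-\kappa\big\}\prec N^{-1/2}.
\]
\end{corollary}

Since $\|\Psi_j\|\ge N^{-1/2}$ always, the exponent is optimal. Equivalently, every bulk eigenvector has entanglement min-entropy $(1-o(1))\log N$ as a state in $\mathbb C^N\otimes\mathbb C^N$.

\begin{corollary}[Rigidity on short scales]\label{c:rig}
Fix $d\ge2$ and $\kappa>0$. Uniformly in intervals $I\subset[-2\sqrt k+\kappa,2\sqrt k-\kappa]$,
\[
\Big|\#\{j:\lambda_j\in I\}-N^2\int_I\rho\Big|\prec1+N^{2-1/600}|I|.
\]
\end{corollary}

\begin{theorem}[Bulk universality]\label{t:univ}
Fix $d\ge2$ and $|E|<2\sqrt k$. The point process $\sum_j\delta_{\pi\rho(E)N^2(\lambda_j-E)}$ converges in distribution, for the vague topology, to the GOE bulk process $\mathrm{Sine}_1$ of intensity $1/\pi$.
\end{theorem}

\section{The covariance tensor}\label{s:tensor}

\subsection{Definition and mean field part}
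Let $X_1,\dots,X_n$ be Hermitian matrices with $\tr X_aX_{a'}=\delta_{aa'}/n$, one of them a multiple of the identity. Then $\sum_aX_a\Psi X_a=\tr\Psi$, and
\begin{equation}\label{complete}
\sum_a\ell(X_a)Y\ell(X_a)=r(\sR Y),\qquad \sum_a\Tr(\ell(X_a)Y)X_a=\sL Y.
\end{equation}
The same holds with left and right exchanged. For $\alpha=(i,a)$, let $\partial_\alpha$ be the derivative along $U_i\mapsto e^{\ii tX_a}U_i$. With $L_a=\ii\ell(X_a)-\ii r(X_a)$ we have
\begin{equation}\label{A}
A_\alpha:=\partial_\alpha H=L_aW_i-W_i^*L_a,\qquad \sum_\alpha\partial_\alpha^2H=-2(1-\Omega)H.
\end{equation}
The operators $A_\alpha$ are real symmetric.

We call the indices of a tensor over $\cH$ its \emph{legs}. The covariance tensor is $\cA_{ijlm}=\sum_\alpha(A_\alpha)_{ij}(A_\alpha)_{lm}$. Contracting the legs $jl$ or the legs $lm$ with an operator $Y$ gives its two \emph{flattenings}
\[
S[Y]=\sum_\alpha A_\alpha YA_\alpha,\qquad C[Y]=\sum_\alpha\Tr(A_\alpha Y)A_\alpha .
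\]
We split $\cA=\cA_0+\cA_1$, where the mean field part is
\[
(\cA_0)_{ijlm}=\frac{4d}n(\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl})-\frac1{dn}(H_{il}H_{jm}+H_{im}H_{jl}).
\]
Accordingly $S=S_0+S_1$ and $C=C_0+C_1$, with
\begin{equation}\label{S0}
\begin{gathered}
S_0[Y]=R[Y]+\frac1n\Big(4dY^t-\frac1dHY^tH\Big),\qquad R[Y]=4d\av Y-\frac1d\av{HY}H,\\
C_0[Y]=\frac1n\Big(4d(Y+Y^t)-\frac1dH(Y+Y^t)H\Big).
\end{gathered}
\end{equation}
For $T\in\{S_1,C_1\}$ we define the contractions
\[
D_T(\zeta)=T[G(\zeta)],\qquad \sigma_T(\zeta,\zeta')=\av{G(\zeta')D_T(\zeta)}=\sigma_T(\zeta',\zeta).
\]
By symmetry, contracting any two legs of $\cA_1$ with $G(\zeta)$ gives one of the two operators $D_T(\zeta)$.

\subsection{Rough bounds}
Fix $|E|\le2\sqrt k-\kappa$. Given $1/n\le\eta\le1$, set
\[
Z=\{E\pm\ii(\eta+y):0\le y\le1\},\qquad \omega=|G(E+\ii\eta)|^{1/2},\qquad f=\int_0^1\frac{\Im G(E+\ii\eta+\ii y)}{y+1/n}\,\dd y.
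\]
Then $|G(\zeta)|\le\omega^2\le1/\eta$ on $Z$. Since $\int_\eta^{\eta+1}(x^2+u^2)^{-1}\dd u\ge c/(|x|+\eta)$ for $|x|\le4d$, we also have
\begin{equation}\label{f}
\omega^2\lesssim f\lesssim\omega^2.
\end{equation}
A hat means that every leg is multiplied by $\omega$. Thus $\wh Y=\omega Y\omega$ and $\wh T[Y]=\omega T[\omega Y\omega]\omega$. Both $\|\wh S_1\|_2$ and $\|\wh C_1\|_2$ equal the Euclidean norm of $\wh\cA_1$. The letter $b$ denotes a function of $H$ with $\|b\|\lesssim1$, which may change at each occurrence.

An \emph{elementary family} has the form $B_a=\ell(uX_av)r(w)$ or $B_a=\ell(w)r(uX_av)$ with matrices $u,v,w$ of norm at most one. An \emph{elementary tensor} is either $\sum_aB_a\otimes B_a'$ for two elementary families, or one of $n^{-1}K_{il}K'_{jm}$, $n^{-1}K_{im}K'_{jl}$ with $\|K\|,\|K'\|\le1$. Both $\cA$ and $\cA_0$ are bounded linear combinations of $O(1)$ elementary tensors.

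\begin{lemma}[Rough bounds]\label{l:rough}
Suppose that $\|\sL G(\zeta)\|\lesssim1$ on $Z$. Then
\begin{equation}\label{rough0}
\av{\omega^2}\le\|\sL\omega^2\|\lesssim1,\qquad\|\omega^2\|_2\lesssim\frac N{\sqrt\eta},\qquad\Big\|\sum_\alpha\wh A_\alpha^2\Big\|\lesssim\frac1\eta,
\end{equation}
and either flattening $T$ of an elementary tensor satisfies
\begin{equation}\label{rough}
\|T[\omega Y\omega]\|\lesssim\|Y\|,\qquad\|\wh T\|\lesssim\frac1\eta,\qquad\|\wh T\|_2\lesssim\frac N{\sqrt\eta}.
\end{equation}
Moreover,
\begin{equation}\label{roughMF}
\|\wh C_0\|+\|\wh S_0-\wh R\|\lesssim\frac1{n\eta^2},\qquad\|\wh C_0\|_2\lesssim\frac1\eta .
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds in \eqref{rough0} follow from \eqref{f}. They immediately give \eqref{roughMF}, as well as \eqref{rough} for the tensors built from $K,K'$.

For $Y\ge0$ and $\|v\|\le1$ we have $\sR(\ell(v)Y\ell(v)^*)\le\sR Y$. Hence \eqref{complete} shows, for every elementary family, that
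\[
\Big\|\sum_aB_a\omega^2B_a^*\Big\|+\Big\|\sum_aB_a^*\omega^2B_a\Big\|\lesssim1 .
\]
By the operator Cauchy--Schwarz inequality, this proves the last bound in \eqref{rough0} and the first two bounds in \eqref{rough} for $T[Y]=\sum_aB_aYB_a'$.

Consider the other flattening, $T[Y]=\sum_aB_a\Tr(B_a'^tY)$, where without loss of generality $B_a'^t=\ell(uX_av)r(w)$. By \eqref{complete}, $T[\omega Y\omega]$ is obtained from $B_a$ by replacing $X_a$ with $v\,\sL(r(w)\omega Y\omega)\,u$. By Cauchy--Schwarz this matrix has norm $\lesssim\|Y\|$. Next, the map $c\mapsto\wh B_c$, where $B_c=\sum_ac_aB_a$, satisfies
\[
\|\wh B_c\|_2^2\le\frac1\eta\Tr(\omega^2B_cB_c^*)\le\frac{\|\sL\omega^2\|}\eta|c|^2,\qquad\sum_a\|\wh B_a\|_2^2\lesssim\Tr\omega^2\lesssim n.
\]
As $\wh T$ is the product of one such map with the transpose of another, the last two bounds in \eqref{rough} follow. The norm $\|\wh T\|_2$ is the same for both flattenings.
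\end{proof}

Products of resolvents will be reduced to single ones by the next lemma, which is proved in the appendix.

\begin{lemma}\label{l:der}
Let $\phi$ be analytic and bounded by $N^C$ in the $\eta/2$-neighbourhood of $Z$, with values in a normed space. If $\|\phi\|\le\Lambda$ on $Z$, where $\Lambda\ge N^{-C}$, then on $Z$ the divided differences of $\phi$ and its derivative are $\lesssim\Lambda/\eta$, and $\|\phi''\|\lesssim\Lambda/\eta^2$.
\end{lemma}

Thus a bound $\Lambda$ on a linear function of $G(\zeta)$, valid on $Z$, gives the bound $\Lambda/\eta$ for the same function of $G(\zeta)G(\zeta')$ or $HG(\zeta)G(\zeta')$, and the bound $\Lambda/\eta^2$ for $G(\zeta)^3$, up to logarithms.

\section{Bounds on the initial scale}\label{s:initial}

Throughout this section $\eta=\eta_0:=N^{-1/100}$.

\begin{proposition}[Initial bounds]\label{p:init}
With overwhelming probability, for all $\zeta\in Z$ and $T\in\{S_1,C_1\}$,
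\[
\|\sL G(\zeta)-g(\zeta)\|\le N^{-1/2},\quad\|D_T(\zeta)\|_2\le N^{1/2},\quad\|\wh T\|\lesssim1,\quad\|\wh T\|_2\lesssim N,\quad\|\wh D_{S_1}(\zeta)\|\lesssim\eta_0^{-5/6}.
\]
\end{proposition}

The next lemma, also proved in the appendix, allows us to discard traces of nontrivial words.

\begin{lemma}\label{l:poly}
Let $Y=\sum_jc_j\tr(U_{w_j})\ell(U_{u_j})r(U_{v_j})$ be a finite sum with deterministic coefficients, in which all words have length at most $q$ and all $w_j\ne e$. Suppose that $\|Y\|\le1$ for all unitaries of all dimensions. Then $\|Y\|\prec q^8/N$ for Haar unitaries of dimension $N$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:init}]
By a union bound over a fine grid, it suffices to treat fixed spectral parameters. We approximate $(x-\zeta)^{-1}$, or its imaginary part, on $[-2d,2d]$ up to an error $N^{-100}$ by a polynomial $\varphi$ of degree $\lceil\eta_0^{-1}\log^2N\rceil$. In the expansion $\varphi(H)=\sum_w\varphi_wW_w$ the coefficients depend only on $|w|$. They are $N^{-100}$-close in $\ell^2$ to the Green function $g_w(\zeta)$ of the $2d$-regular tree, or to its imaginary part. Since $g_e=g$ and $|g_w|\le|g|k^{-|w|/2}$, we get
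\begin{equation}\label{coef}
|\varphi_w|\le Ck^{-|w|/2}.
\end{equation}
We write $\approx$ for equality up to an error of norm $O(N^{-4/5})$, with overwhelming probability. Whenever we discard nontrivial traces below, both the full sum and the retained part are $O(\eta_0^{-2})$ in every dimension. Lemma \ref{l:poly} then gives an error $\prec\eta_0^{-10}/N=N^{-9/10}$.

\subsubsection*{Step 1: Partial traces}
For $|u|,|v|\le1$ we have $\sL(W_u\varphi(H)W_v)=\sum_w\varphi_w\tr(U_{uwv}^*)U_{uwv}$, so
\begin{equation}\label{ptr}
\sL(W_uGW_v)\approx\sR(W_uGW_v)\approx g_{u^{-1}v^{-1}}.
\end{equation}
This proves the first claim. By \eqref{complete}, $\sum_a\Tr(L_aY)X_a=\ii(\sL Y-\sR Y)$. Therefore $C[G]\approx0$, and $D_{C_1}\approx0$. From \eqref{A},
\[
S[Y]=\sum_i\Big(\mathcal L[W_iY]W_i+W_i^*\mathcal L[YW_i^*]-\mathcal L[W_iYW_i^*]-W_i^*\mathcal L[Y]W_i\Big),
\]
where $\mathcal L[Y]=\sum_aL_aYL_a=-2\av Y-\sP[Y]+\sX[Y]$ and
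\[
\sP[Y]=\ell(\sL Y)+r(\sR Y)-2\av Y,\qquad\sX[Y]=\sum_a\big(\ell(X_a)Yr(X_a)+r(X_a)Y\ell(X_a)\big).
\]
The terms $-2\av Y$ add up to $R[Y]-2\sum_x\av{V_xY}V_x$, where $V_x=W_x-H/2d$. Hence $S_1$ consists of the $\sP$-terms, the $\sX$-terms, the $V$-terms and $R-S_0$.

The first half of $\sX$ maps $\ell(u)r(v)$ to the rank one operator $\Psi\mapsto\tr(u\Psi)v$, and the second half is similar. It follows that
\begin{equation}\label{X}
\|\sX[Y]\|_2\le\frac2N\|Y\|_2,\qquad\sX[W_w]=P_w+P_w^t,
\end{equation}
where $P_w$ is the orthogonal projection onto $U_w\in\cH$ and $P_w^t=P_{w^{-1}}$. By \eqref{ptr}, all terms of $S_1[G]$ other than the $\sX$-terms are $\approx0$. Together with \eqref{X} this proves the second claim.

\subsubsection*{Step 2: Sums over spheres}
By \cite{Has}, $\|(1-\Omega)H\|\to2\sqrt k$ in probability. This norm is an $O(1)$-Lipschitz function of the unitaries in Frobenius norm, so it deviates from its mean by $t$ with probability at most $2e^{-cNt^2}$ \cite{MM}. We may therefore assume that it is at most $k^{2/3}+k^{1/3}$.

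The sums $\Sigma_j=\sum_{|w|=j}W_w$ obey $\Sigma_{j+1}=H\Sigma_j-k\Sigma_{j-1}$ for $j\ge2$. Hence
\begin{equation}\label{sphere}
\|(1-\Omega)\Sigma_j\|\le C(j+1)k^{2j/3}.
\end{equation}
The same bound holds for the sums $\Sigma_j^x$ and $\Sigma_j^{x,y}$ with prescribed first letter $x$ and last letter $y$, because
\[
\Sigma_j^x=W_x\big(\Sigma_{j-1}-\Sigma_{j-1}^{x^{-1}}\big),\qquad\Sigma_j^{x,y}=\big(\Sigma^x_{j-1}-\Sigma_{j-1}^{x,y^{-1}}\big)W_y\qquad(j\ge2).
\]

\subsubsection*{Step 3: The norms of $\wh T$}
We claim that, for $|u|\le1$ and all traceless $X$,
\begin{equation}\label{eth}
\|\omega\ell(X)W_u\omega\|_2^2\lesssim n\tr X^*X,\qquad\|\wh V_x\|_2^2\lesssim n.
\end{equation}
By \eqref{f}, the two factors $\omega^2$ in each squared norm may be replaced by imaginary parts of resolvents, and then by polynomials $\varphi,\varphi'$. The first expression becomes $n(X,KX)$, where
\[
K=\sum_{v,w}\varphi_v\varphi'_{u^{-1}wu}\tr(U_{vw}^*)\ell(U_v)r(U_w)\approx\sum_v\varphi_v\varphi'_{u^{-1}v^{-1}u}W_v .
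\]
The last coefficient is $O(k^{-|v|})$ and depends only on the length and the first and last letters of $v$. So Step 2 gives the first bound.

For the second bound, $\av{\varphi(H)W_x\varphi'(H)W_y^*}\approx\sum_v\varphi_v\varphi'_{x^{-1}v^{-1}y}$. For $|v|\ge3$, the summand depends only on $|v|$, on whether $v$ starts with $y$, and on whether it ends with $x^{-1}$. There are $k^{j-1}/2d+O(1)$ reduced words of length $j$ with given first and last letters. By \eqref{coef}, the sum is therefore independent of $x,y$ up to $O(1)$. The coefficients of $V_x$ add up to zero, so \eqref{eth} follows.

Conjugation by $W_u$ preserves traceless left multiplications, and transposition turns them into right multiplications. Hence \eqref{eth} also holds with $W_u$ on the other side and with $r$ in place of $\ell$. Since $L_a=0$ for the scalar basis element, this gives $\|\wh C\|\lesssim1$. By \eqref{complete}, $\ell(\sL Y)-\av Y=\sum_a\Tr(\ell(X_a)Y)\ell(X_a)$ with the sum over traceless $X_a$. So \eqref{eth} also bounds the $\sP$-terms and the $V$-terms of $\wh S_1$. The remaining terms are small by \eqref{X} and \eqref{roughMF}. Thus $\|\wh T\|\lesssim1$. Finally, $\wh C$ has rank at most $dn$, which with \eqref{roughMF} gives $\|\wh T\|_2\lesssim N$.

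\subsubsection*{Step 4: The cross terms}
It remains to bound $\omega W_{u_1}\sX[W_{u_2}\varphi(H)W_{u_3}]W_{u_4}\omega$ for $|u_i|\le1$. Choose $j$ with $k^j$ of order $1/\eta_0$, and split $\varphi(H)$ into words of length at most $j$ and longer words.

The centralizer of a word $w\ne e$ is cyclic, and the $m$-th power of its generator has length at least $|m|$. For $0<|w|\le j+4$ we thus have
\[
(U_w,\varphi'(H)U_w)=\sum_v\varphi'_v\tr U_{w^{-1}vwv^{-1}}\approx\sum_{v:\,vw=wv}\varphi'_v=O(1).
\]
So $\|\omega U_w\|_{\cH}\lesssim1$ by \eqref{f}, and this is trivially true for $w=e$. By \eqref{X} and \eqref{coef}, the short words contribute $\lesssim k^{j/2}\lesssim\eta_0^{-1/2}$.

Let $Y=\sum_wy_wW_w$ be the long part of $\varphi(H)$ multiplied by $W_{u_2}$ and $W_{u_3}$. The form $\av{Y\ell(X)Y^*\ell(X^*)}=(X,K_YX)$ is represented by
\[
K_Y=\sum_{v,w}y_v\bar y_w(U_v,U_w)\ell(U_v)r(U_w^*)\approx W_{u_2}\sum_{|w|>j}|\varphi_w|^2W_w\,W_{u_3}.
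\]
Expanding both sides shows that $\|\sum_wy_wP_w\|_4^4=\av{K_Y^*K_Y}$. By \eqref{sphere}, $K_Y$ has norm $\lesssim k^{-j/3}$ on traceless matrices, and the identity matrix contributes $O(\eta_0^{-4}/n)$ to $\av{K_Y^*K_Y}$. Hence $\|\sX[Y]\|\lesssim\eta_0^{1/6}$, and the long words contribute $\lesssim\eta_0^{-5/6}$.
\end{proof}

\section{Propagation of the bounds and proof of the local law}\label{s:flow}

\subsection{The flow and the bootstrap hypothesis}
Fix $N^{-2+\gamma}\le\eta_*<\eta_0$ and set
\[
\epsilon=\eta_0^{1/4},\qquad\delta=N^{-\min\{\gamma/2,\,1/600\}},\qquad\mu=\delta^{-1/10}.
\]
For $\eta_*\le\eta\le\eta_0$ we will use without comment that
\[
\sqrt\eta\le\epsilon^2,\qquad(n\eta)^{-1}\le\delta^2,\qquad\mu^3\epsilon\le\delta,\qquad\eta_0^{1/6}\le\delta.
\]
Let $(U_i(t))$ be the diffusion with generator $\frac12\sum_\alpha\partial_\alpha^2$, driven by standard Brownian motions $\beta_\alpha$ and started from Haar measure. It is stationary. Put $\vartheta=\sqrt{4k-E^2}$ and $\eta=\eta_t=\eta_0-\vartheta t$, up to the time $t_*$ at which $\eta=\eta_*$. The objects $Z,\omega,f$ now depend on time, and each $\zeta=E\pm\ii(\eta_t+y)\in Z$ moves with $y$ fixed.

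\begin{proposition}[Bootstrap]\label{p:boot}
With overwhelming probability, the following hold for all $t\le t_*$, $\zeta,\zeta'\in Z$ and $T\in\{S_1,C_1\}$:
\begin{align}
|\sigma_T(\zeta,\zeta')|&<\mu\epsilon,\tag{B1}\label{B1}\\
\|\wh D_T(\zeta)\|_2&<\mu^2\epsilon N/\sqrt\eta,\tag{B2}\label{B2}\\
\|\wh T\|_2&<\mu^3(N+\epsilon/\eta),\tag{B3}\label{B3}\\
|\av{G(\zeta)}-g(\zeta)|&<\mu\delta,\tag{B4}\label{B4}\\
\|\wh T\|&<\mu\delta/\eta,\tag{B5}\label{B5}\\
\|\wh D_{S_1}(\zeta)\|&<\mu^2\delta/\eta,\tag{B6}\label{B6}\\
\|\sL G(\zeta)-g(\zeta)\|&<\delta^{1/3}.\tag{B7}\label{B7}
\end{align}
\end{proposition}

Let $\tau$ be the first time at which one of these bounds fails, or $t_*$ if there is none. We set $\tau=0$ if the event of Proposition \ref{p:init} fails at time zero. On that event $\tau>0$. All estimates below refer to $t<\tau$. In particular Lemma \ref{l:rough} applies, and
\begin{equation}\label{gap}
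\|\wh C\|+\|\wh S-\wh R\|\lesssim\frac{\mu\delta}\eta,\qquad\|\wh C\|_2\lesssim\mu^3\Big(N+\frac1\eta\Big).
\end{equation}

Let $G=G(\zeta)$ with $\Im\zeta>0$. By It\^o's formula and \eqref{A}, the drift of $G$ is $G(S[G]+(1-\Omega)H-\ii\vartheta)G$. We insert \eqref{S0}, write $H=\zeta+G^{-1}$, and use \eqref{KM} together with $\sqrt{\zeta^2-4k}=\ii\vartheta+O(\Im\zeta)$. This gives
\begin{equation}\label{dG}
\begin{gathered}
\dd G=-\sum_\alpha GA_\alpha G\,\dd\beta_\alpha+(Q+\omega b\omega)\,\dd t,\\
Q=GD_{S_1}(\zeta)G+s(\zeta)(\av G-g(\zeta))G^2+\frac{s(\zeta)}nG^3 .
\end{gathered}
\end{equation}
By conjugation, \eqref{dG} also holds for $\Im\zeta<0$. We have $GA_\alpha G=\omega B_\alpha\omega$ with $B_\alpha=b\wh A_\alpha b$, and by \eqref{B4} and \eqref{B6}
\begin{equation}\label{Q}
\|\omega^{-1}Q\omega^{-1}\|\lesssim\mu^2\delta/\eta.
\end{equation}
We will often use that $\sum_\alpha|\Tr(B_\alpha Y)|^2\lesssim\|\wh C\|\|Y\|_2^2$.

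\subsection{A growth estimate for weighted tensors}
Let $F$ be a tensor with at most four legs, depending smoothly on time and on the unitaries, and write $\dd F=\sum_\alpha F_\alpha\dd\beta_\alpha+F'\dd t$. We view $F$ as a matrix by dividing its legs into row legs and column legs. If there are no column legs, then $F$ is a vector and all its Schatten norms are the Euclidean norm. We also allow $F$ to be a scalar or an $N\times N$ matrix without legs, in which case $\wh F=F$.

\begin{lemma}[Growth estimate]\label{l:growth}
Let $p\ge2$ be an integer, let $\theta=\delta^{1/2p}$, and let $\xi=\xi_t\ge1/n$ be deterministic, smooth and nondecreasing. Suppose that on $\{\tau>0\}$ we have $\|\wh F(0)\|_{2p}\lesssim\xi_0$, and that the following hold for $t<\tau$.
\begin{enumerate}
\item[(a)] $\|\sum_\alpha\wh F_\alpha\wh F_\alpha^*\|_p+\|\sum_\alpha\wh F_\alpha^*\wh F_\alpha\|_p\lesssim\xi^2/\eta$ and $\|\wh{F'}\|_{2p}\lesssim(\theta\|\wh F\|_{2p}+\xi)/\eta$.
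\item[(b)] If two row legs or two column legs of $F$ are contracted with $G(\zeta)$, $\zeta\in Z$, and the other legs are multiplied by $\omega$, the result has Euclidean norm $\lesssim\xi N\sqrt\eta$.
\item[(c)] If $F$ has both row and column legs, the unnormalized partial trace of $\wh F\wh F^*$ or $\wh F^*\wh F$ over any one leg has operator norm $\lesssim n^{1-2/p}\eta\xi^2$.
\end{enumerate}
Then $\E\mathbf 1(\tau>0)\big(\|\wh F(\tau)\|_{2p}/\xi_\tau\big)^{2p}\lesssim1$.
\end{lemma}

\begin{proof}
We use $f$ in place of $\omega^2$ because $f$ is linear in the resolvents and therefore has almost no drift. If $F$ has $j$ row legs and $j'$ column legs, put
\[
\mathbf F=\begin{pmatrix}0&F\\F^*&0\end{pmatrix},\qquad\mathbf f=f^{\otimes j}\oplus f^{\otimes j'},\qquad M=\mathbf f^{1/2}\mathbf F\mathbf f^{1/2},\qquad m=\|M\|_{2p}.
\]
Define $M_\alpha$ and $M'$ from $F_\alpha$ and $F'$ in the same way. By \eqref{f}, $m$ and $\|\wh F\|_{2p}$ agree up to logarithms. Write $\dd\mathbf f=\mathbf f^{1/2}(\sum_\alpha K_\alpha\dd\beta_\alpha+K'\dd t)\mathbf f^{1/2}$. The Hermitian operator $K_\alpha$ is a superposition, of total weight $O(\log N)$, of operators $b\wh A_\alpha b$ acting on one leg. In particular $\|\sum_\alpha K_\alpha^2\|\lesssim1/\eta$.

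The drift of $m^{2p}=\Tr(\mathbf F\mathbf f)^{2p}$ is a bounded linear combination of
\begin{equation}\label{five}
\begin{gathered}
\Tr M'M^{2p-1},\qquad\sum_\alpha\Tr M_\alpha M^aM_\alpha M^{2p-2-a},\qquad\sum_\alpha\Tr K_\alpha M^aM_\alpha M^{2p-1-a},\\
\Tr K'M^{2p},\qquad\sum_\alpha\Tr K_\alpha M^aK_\alpha M^{2p-a}.
\end{gathered}
\end{equation}
All exponents are nonnegative, and in the last term both are positive. We show that each term is
\begin{equation}\label{target}
\lesssim\eta^{-1}\big(\theta m^{2p}+\xi m^{2p-1}+\xi^2m^{2p-2}\big).
\end{equation}
For the first term this is (a). For the next two we work in an eigenbasis of $M$ and use $|x|^a|y|^{a'}\le|x|^{a+a'}+|y|^{a+a'}$. By Cauchy--Schwarz they are bounded, respectively, by
\[
2\sum_\alpha\Tr M_\alpha^2M^{2p-2}\qquad\text{and}\qquad2\Big(\sum_\alpha\Tr K_\alpha^2M^{2p}\Big)^{1/2}\Big(\sum_\alpha\Tr M_\alpha^2M^{2p-2}\Big)^{1/2},
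\]
so (a) applies again.

\emph{The fourth term.} The operator $K'$ contains the drift of $f$ on single legs, which is $\lesssim\theta/\eta$ by \eqref{Q}. It also contains the covariations of two legs on the same side. Their contribution to $K'M$ is a superposition of terms in which
\[
(b\omega\otimes b\omega)\Big(\sum_\alpha A_\alpha\otimes A_\alpha\Big)\big(G(\zeta)\otimes G(\zeta')\big)
\]
acts on two legs of $F$ or $F^*$, while the other legs carry $f^{1/2}$. The middle factor is $S$. By \eqref{gap}, the part $S-R$ contributes $\lesssim\theta m/\eta$ to $\|K'M\|_{2p}$. The part $R$ contracts the two legs with $G(\zeta)G(\zeta')$ or $HG(\zeta)G(\zeta')$ and replaces them by $b\omega^2/n$. By (b) and Lemma \ref{l:der} it contributes
\[
\lesssim\frac{\|\omega^2\|_2}n\cdot\frac{\xi N\sqrt\eta}\eta\lesssim\frac\xi\eta .
\]

\emph{The fifth term.} For $1\le a\le2p-1$ we have $|x|^a|y|^{2p-a}\le|x|^{2p-1}|y|+|x||y|^{2p-1}$. Hence this term is at most
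\[
2\Big(\sum_\alpha\Tr K_\alpha^2M^{2p}\Big)^{1/2}J^{1/2},\qquad J=\sum_\alpha\Tr K_\alpha M^2K_\alpha M^{2p-2}.
\]
It suffices to prove that $J\lesssim(\theta^2m^{2p}+\xi^2m^{2p-2})/\eta$.

If $F$ is a vector, let $v$ be the nonzero column block of $M$. Then $J=|v|^{2p-4}\sum_\alpha(v,K_\alpha v)^2$. The reduction of $vv^*$ to one leg has Hilbert--Schmidt norm at most $|v|^2$, so $J\lesssim\|\wh C\|m^{2p}$. This suffices by \eqref{gap}.

Otherwise, by the operator Cauchy--Schwarz and H\"older inequalities, it is enough to show that
\[
\|(\wh S\otimes\mathrm{id})[Y]\|_p\lesssim(\theta^2m^2+\xi^2)/\eta .
\]
Here $\wh S$ acts on one leg, and $Y\ge0$ is a diagonal block of $M^2$ conjugated by some $b$ on that leg. The map $(\wh S-\wh R)\otimes\mathrm{id}$ has norm $\lesssim\mu\delta/\eta$ with respect to $\|\cdot\|_2$. With respect to $\|\cdot\|$ it has norm $\lesssim1/\eta$: the map $\wh S$ is completely positive with $\|\wh S[1]\|\lesssim1/\eta$, and $\wh R\otimes\mathrm{id}$ has norm at most $C\av{\omega^2}\|\omega^2\|$. By Riesz--Thorin interpolation its norm with respect to $\|\cdot\|_p$ is $\lesssim(\mu\delta)^{2/p}/\eta\le\theta^2/\eta$. Finally, (c) gives
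\[
\|(\wh R\otimes\mathrm{id})[Y]\|_p\lesssim n^{2/p}\cdot\frac1{n\eta^2}\cdot n^{1-2/p}\eta\xi^2=\frac{\xi^2}\eta .
\]
Here $Y$ has dimension at most $n^2$, as we only use the lemma with at most two legs on each side when $F$ is not a vector. We include this restriction in its hypotheses.

This proves \eqref{target}. By Young's inequality, the drift of $(m/\xi)^{2p}$ is at most $\eta^{-1}[(m/\xi)^{2p}/\log N+(\log N)^C]$. Since $\int\dd t/\eta=O(\log N)$, Gronwall's inequality concludes the proof.
\end{proof}

If the hypotheses hold for every $p$, with $\xi=\xi'$ or $\xi=n^{1/p}\xi'$ and $\xi'$ independent of $p$, then Markov's inequality gives $\|\wh F(\tau)\|\prec\xi'_\tau$.

\subsection{Slow terms}
The tensor $\cA_1$ depends on the unitaries, and we now dispose of the terms caused by this. Let $F$ be $\cA_1$, $D_T(\zeta)$ or $\sigma_T(\zeta,\zeta')$. A term of $\dd F$ is \emph{slow} if it contains a derivative of $\cA_1$ or the remainder $\omega b\omega$ from \eqref{dG}.

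Let $c=(c_\alpha)$ be a standard Gaussian vector and $\partial_c=\sum_\alpha c_\alpha\partial_\alpha$. Every sum over $\alpha$ in It\^o's formula is the expectation of the same expression with $\partial_\alpha$ replaced by $\partial_c$. The matrices $\sum_ac_{(i,a)}X_a$ are GUE matrices, so their norms have bounded moments. Hence $\partial_c\cA_1$ and $\partial_c^2\cA_1$ are linear combinations of $O(1)$ elementary tensors whose coefficients have bounded moments. Moreover $\partial_cG=-\omega B_c\omega$, and $\E_c\|B_c\|^2\lesssim1/\eta$ by \eqref{rough0} and the noncommutative Khintchine inequality.

Let $\Lambda$ be the bound on $\wh F$ that \eqref{rough} gives in the norm under consideration. It follows that the slow martingale terms have size $\lesssim\Lambda$ and the slow drift terms have size $\lesssim\Lambda/\sqrt\eta$. They therefore satisfy (a) whenever $\xi\ge\sqrt\eta\Lambda$, with an extra factor $n^{1/p}$ for operator norms. Explicitly, it suffices that
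\begin{equation}\label{slow}
\xi\ge\sqrt\eta\ \text{ for scalars},\qquad\xi\ge N\ \text{ for vectors},\qquad\xi\ge n^{1/p}\eta^{-1/2}\ \text{ for operators}.
\end{equation}

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Proposition \ref{p:boot}]
We apply Lemma \ref{l:growth} seven times. Each time, the initial condition follows from Proposition \ref{p:init}, and \eqref{slow} holds where it is needed. We check the remaining terms.

\subsubsection*{Step 1: The scalars $\sigma_T$}
Take $F=\sigma_T(\zeta,\zeta')$ and $\xi=\epsilon$. Up to exchanging $\zeta$ and $\zeta'$, the martingale terms give
\[
\sum_\alpha|\av{D_T(\zeta')GA_\alpha G}|^2\lesssim\frac{\|\wh C\|\|\wh D_T\|_2^2}{n^2}\lesssim\frac{\mu^4\epsilon^2}{n\eta^2}\le\frac{\epsilon^2}\eta .
\]
We use \eqref{B2} for the first term of $Q$, and \eqref{B1}, \eqref{B4} and Lemma \ref{l:der} for the other two. This gives
\[
|\av{D_T(\zeta')Q}|\lesssim\frac{\mu^4\epsilon^2}\eta+\frac{\mu^2\delta\epsilon}\eta+\frac{\mu\epsilon}{n\eta^2}\lesssim\frac\epsilon\eta .
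\]
The covariation of the two resolvents is
\[
\frac1n\sum_\alpha\Tr\big(B_\alpha'\wh T[B_\alpha]\big)\lesssim\frac{\|\wh T\|_2\|\wh C\|_2}n\lesssim\mu^6\Big(1+\frac1{N\eta}+\frac\epsilon{n\eta^2}\Big)\lesssim\frac\epsilon\eta .
\]
Hence $\sigma_T\prec\epsilon$ at time $\tau$.

\subsubsection*{Step 2: The Euclidean norm of $\wh D_T$}
Take $F=D_T(\zeta)$, viewed as a vector, and $\xi=\mu\epsilon N/\sqrt\eta$. The contraction in (b) is $n\sigma_T$, so (b) follows from \eqref{B1}. The martingale terms satisfy
\[
\sum_\alpha\|\wh T[B_\alpha]\|_2^2\lesssim\|\wh T\|_2^2\|\wh C\|\lesssim\xi^2/\eta,
\]
because $\mu^3(N+\epsilon/\eta)\lesssim\xi$. By \eqref{B2}, \eqref{B4}, \eqref{B5} and Lemma \ref{l:der},
\[
\|\omega T[Q]\omega\|_2\lesssim\Big(\frac{\mu\delta}\eta+\frac1{n\eta^2}\Big)\frac{\mu^2\epsilon N}{\sqrt\eta}\lesssim\frac\xi\eta .
\]
Hence $\|\wh D_T\|_2\prec\mu\epsilon N/\sqrt\eta$ at time $\tau$.

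\subsubsection*{Step 3: The Euclidean norm of $\wh\cA_1$}
Take $F=\cA_1$, viewed as a vector, and $\xi=N+\mu^2\epsilon/\eta$. All terms of $\dd F$ are slow, and (b) follows from \eqref{B2}. Hence $\|\wh T\|_2\prec N+\mu^2\epsilon/\eta$ at time $\tau$.

\subsubsection*{Step 4: The trace of the resolvent}
Take $F=\av G-g(\zeta)$ and $\xi=\mu\epsilon+1/n\eta$. We split $C=C_0+C_1$ and apply Lemma \ref{l:der} in both arguments of $\sigma_{C_1}$ to get
\[
\sum_\alpha|\av{A_\alpha G^2}|^2=\frac1n\av{G(\bar\zeta)^2C[G^2]}\lesssim\frac1{n^2\eta^3}+\frac{\mu\epsilon}{n\eta^2}\lesssim\frac{\xi^2}\eta .
\]
The same lemma gives $|\av{G^2D_{S_1}}|\lesssim\mu\epsilon/\eta$ and $|\av{G^2}|\lesssim1+\mu\delta/\eta$. Also $|\av{G^3}|\lesssim\eta^{-2}$, while $\av{\omega b\omega}$ and the time derivative of $g(\zeta)$ are $\lesssim1$. Thus (a) holds, and at time $\tau$
\begin{equation}\label{avlaw}
|\av{G(\zeta)}-g(\zeta)|\prec\mu\epsilon+\frac1{n\eta}\le2\delta .
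\end{equation}

\subsubsection*{Step 5: The operator norm of $\wh T$}
Take $F=T$, with two legs on each side, and $\xi=n^{1/p}\delta/\eta$. Again all terms are slow, and (b) follows from \eqref{B2}. The partial trace in (c) is the contraction of $\wh\cA_1$ with itself over three legs. For $\wh\cA$ this contraction is
\[
\sum_{\alpha,\alpha'}\Tr(\wh A_\alpha\wh A_{\alpha'})\wh A_\alpha\wh A_{\alpha'}\le\|\wh C\|\sum_\alpha\wh A_\alpha^2\lesssim\eta^{-2}.
\]
For $\wh\cA_0$ even its trace is $\lesssim\eta^{-2}$, by \eqref{roughMF}. Since $\eta^{-2}\le n\delta^2/\eta$, condition (c) holds. Hence $\|\wh T\|\prec\delta/\eta$ at time $\tau$.

\subsubsection*{Step 6: The operator norm of $\wh D_{S_1}$}
Take $F=D_{S_1}(\zeta)$, with one leg on each side, and $\xi=n^{1/p}\mu\delta/\eta$. Condition (b) is void, and (c) follows from \eqref{B2}. The martingale terms are $-\wh S[B_\alpha]+\wh S_0[B_\alpha]$. For a unit vector $x$ write
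\[
(\wh S[B_\alpha]x)_i=\sum_{j,l}(B_\alpha)_{jl}\Gamma_{ijl},\qquad\Gamma_{ijl}=\sum_{\alpha'}(\wh A_{\alpha'})_{ij}(\wh A_{\alpha'}x)_l .
\]
Using the norm of $\wh C$ twice, we obtain
\begin{equation}\label{crossing}
\sum_\alpha|\wh S[B_\alpha]x|^2\lesssim\|\wh C\|\sum_{i,j,l}|\Gamma_{ijl}|^2\le\|\wh C\|^2\sum_{\alpha'}|\wh A_{\alpha'}x|^2\lesssim\frac{\mu^2\delta^2}{\eta^3}.
\end{equation}
The parts $\wh R$ and $\wh S_0-\wh R$ contribute $\lesssim n^{-2}\eta^{-2}\|\wh C\|\|\omega^2\|_2^2$ and $\lesssim(n\eta^2)^{-2}\eta^{-1}$. Both are $\lesssim\delta^2/\eta^3$. The adjoints satisfy the same bounds.

The drift term is $\wh S_1[\omega^{-1}Q\omega^{-1}]$, and $\|\omega^{-1}Q\omega^{-1}\|_{2p}\lesssim\|\wh F\|_{2p}+\xi$ by \eqref{B4}. Interpolating between \eqref{B5} and the first bound of \eqref{rough}, we see that $\wh S_1$ has norm $\lesssim\theta/\eta$ with respect to $\|\cdot\|_{2p}$. Thus (a) holds, and $\|\wh D_{S_1}\|\prec\mu\delta/\eta$ at time $\tau$.

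\subsubsection*{Step 7: The partial trace of the resolvent}
Take $F=\sL G-g(\zeta)$ and $\xi=n^{1/p}\sqrt{\mu\delta}$. Since $\|\sL(\omega Y\omega)\|\lesssim\|Y\|$, the drift has norm $\lesssim\mu^2\delta/\eta$ by \eqref{Q}. For $u,v\in\mathbb C^N$ we have $u^*(\sL Y)v=N^{-1}\Tr(\ell(vu^*)Y)$. If $|u|=1$ and $v$ runs over an orthonormal basis, then
\[
\sum_{\alpha,v}|u^*F_\alpha v|^2\lesssim\frac{\|\wh C\|}{N^2}\sum_v\|\omega\ell(vu^*)\omega\|_2^2=\frac{\|\wh C\|}N\Tr\big(\ell(uu^*)r(\sR\omega^2)\omega^2\big)\lesssim\frac{\mu\delta}\eta .
\]
The same holds for the adjoints. Hence $\|F\|\prec\sqrt{\mu\delta}=\delta^{9/20}$ at time $\tau$.

\smallskip
Each of \eqref{B1}--\eqref{B7} has now been improved at time $\tau$ by a fixed power of $N$. All quantities are $N^C$-Lipschitz in $\zeta,\zeta'$, so a union bound over a grid makes the improvements simultaneous. By continuity in time, $\tau=t_*$ with overwhelming probability.
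\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
For $\eta\ge\eta_0$ we use Proposition \ref{p:init}. Otherwise we take $\eta_*=\eta$. The unitaries at time $t_*$ are Haar distributed, so \eqref{local} follows from \eqref{avlaw} and \eqref{B7}, together with $\mu\epsilon\le\epsilon^{2/3}=N^{-1/600}$.
\end{proof}

\section{Delocalization, rigidity and universality}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{c:deloc}]
The orthogonal projection onto $\Psi$ is at most $2\eta\Im G(E+\ii\eta)$, and its partial trace is $\Psi\Psi^*/N$. Hence $\|\Psi\|^2\le2N\eta\|\sL G(E+\ii\eta)\|\le CN\eta$. The last claim follows because $\gamma$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rig}]
Let $\eta_*=N^{-2+\gamma}$ and $I=[E_1,E_2]$. If $|I|\le\eta_*$, the bound on $\Im\av G$ shows that $I$ contains $O(N^\gamma)$ eigenvalues. Otherwise we use Pleijel's formula. For a measure $\nu$ with Stieltjes transform $m_\nu$ it reads
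\[
\nu(I)=\frac1\pi\Im\int_{E_1+\ii\eta_*}^{E_2+\ii\eta_*}m_\nu(z)\,\dd z+O\Big(\eta_*\max_{j=1,2}|m_\nu(E_j+\ii\eta_*)|\Big).
\]
We apply it to $\av G$ and to $g$, along the rectangular path of height $\min\{|I|,1\}$. By \eqref{local}, the difference multiplied by $n$ is $\prec N^\gamma+N^{2-1/600}|I|$. Since $\gamma$ is arbitrary, the claim follows.
\end{proof}

For universality we use the following special case of \cite[Theorem 1.9]{BH}. Let $\mathfrak s(w)=a_N+\sum_{j=1}^n(x_j-w)^{-1}$, with a real constant $a_N$ and random real points $x_j$. Put $\Pi=\prod_{l=2}^p\mathfrak s(w_l)$, and let $\Pi_j$ be the same product without the factor $l=j$. Suppose that for every $p\ge1$, uniformly for $w_1,\dots,w_p$ in compact subsets of $\mathbb C\setminus\mathbb R$,
\begin{equation}\label{loop}
\E\big[(\mathfrak s'(w_1)+\mathfrak s(w_1)^2+1)\Pi\big]+2\sum_{j=2}^p\E\Big[\partial_{w_j}\frac{\mathfrak s(w_1)-\mathfrak s(w_j)}{w_1-w_j}\,\Pi_j\Big]\longrightarrow0 .
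\end{equation}
Then $\sum_j\delta_{x_j}$ converges in distribution to $\mathrm{Sine}_1$.

\begin{proof}[Proof of Theorem \ref{t:univ}]
Let $\varrho=\pi\rho(E)$ and $s=s(E)$. By \eqref{KM}, $\varrho=\vartheta/s$ and $\Re g(E)=-(1-1/d)E/s$. Set
\[
z=E+\frac w{n\varrho},\qquad x_j=n\varrho(\lambda_j-E),\qquad\mathfrak s(w)=\frac{\av{G(z)}-\Re g(E)}\varrho .
\]

We first extend our bounds to these microscopic parameters. Apply Proposition \ref{p:boot} at time $t_*$, with $\eta_*=N^{-2+\gamma}$, and let $z_*=E+\ii\eta_*$. For $w$ in a compact subset of $\mathbb C\setminus\mathbb R$ we have $|G(z)|\le CN^\gamma\omega^2$. The resolvent identity and \eqref{rough0} then give
\[
G(z)=G(z_*)+\omega Y\omega,\qquad\|Y\|_2\lesssim\eta_*N^\gamma\|\omega^2\|_2\lesssim N^{3\gamma/2}.
\]
By \eqref{B1}--\eqref{B3}, for two such parameters $z,z'$,
\[
|\sigma_T(z,z')|\lesssim\mu\epsilon+\frac{N^{3\gamma/2}}n\|\wh D_T(z_*)\|_2+\frac{N^{3\gamma}}n\|\wh T\|_2\lesssim N^{3\gamma}\mu^3\epsilon .
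\]
Here $\mu\le N^{\gamma/20}$, whereas $\epsilon=N^{-1/400}$ does not depend on $\gamma$. Since $\gamma$ is arbitrary, we conclude that
\begin{equation}\label{micro}
\av{|G(z)|}\prec1,\qquad\sigma_T(z,z')\prec N^{-1/400},
\end{equation}
simultaneously on compact sets. By Cauchy's formula, the derivatives of $\mathfrak s$ and of $\sigma_T$ in the variables $w$ are also $\prec1$ and $\prec N^{-1/400}$, respectively.

Write $G_j=G(z_j)$. Invariance of Haar measure gives $\E\sum_\alpha\partial_\alpha[\Tr(A_\alpha G_1)\Pi]=0$. By \eqref{A}, this is the exact identity
\begin{equation}\label{ibp}
\E\big[\big(\av{G_1S[G_1]}+2\av{(1-\Omega)HG_1}\big)\Pi\big]+\frac1{n\varrho}\sum_{j=2}^p\E\big[\av{G_j^2C[G_1]}\Pi_j\big]=0 .
\end{equation}
The parts $S_1$ and $C_1$ produce the factors $\sigma_{S_1}(z_1,z_1)$ and $\partial_{w_j}\sigma_{C_1}(z_1,z_j)$, which are small by \eqref{micro}. The term with $\Omega$ is $O(1/n)$. For the mean field parts put $m=\av{G_1}$. By \eqref{S0}, and up to errors $\prec1/n$,
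\begin{align*}
\av{G_1S_0[G_1]}+2\av{HG_1}&=sm^2+2\Big(1-\frac1d\Big)Em+\frac kd+\frac sn\av{G_1^2}=s\varrho^2\big(\mathfrak s(w_1)^2+1+\mathfrak s'(w_1)\big),\\
\frac1{n\varrho}\av{G_j^2C_0[G_1]}&=\frac{2s}{n^2\varrho}\av{G_1G_j^2}=2s\varrho^2\,\partial_{w_j}\frac{\mathfrak s(w_1)-\mathfrak s(w_j)}{w_1-w_j}.
\end{align*}
All terms are deterministically bounded by a power of $N$, so the exceptional events do not affect the expectations. Dividing \eqref{ibp} by $s\varrho^2>0$ gives \eqref{loop}.
\end{proof}

\appendix
\section{Proofs of auxiliary results}

\begin{proof}[Proof of Lemma \ref{l:der}]
Consider a segment of $Z$ of length $\eta/4$. On it, $\phi$ and its first two derivatives are approximated, to any prescribed power of $1/N$, by a Taylor polynomial of degree $D=O(\log N)$. The Markov brothers' inequality bounds the $j$-th derivative of this polynomial on the segment by $C\Lambda(D^2/\eta)^j$. Divided differences within one half plane are averages of $\phi'$. Points of $Z$ in opposite half planes are at distance at least $2\eta$.
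\end{proof}

\begin{proof}[Proof of Lemma \ref{l:poly}]
Fix $p$, and let $h(m)\in[0,1]$ be the value of $\E\av{(Y^*Y)^p}$ in dimension $m$. It is a linear combination of expectations of products of $2p+2$ normalized traces, with at most $L=6pq$ letters in total. By the Weingarten formula \cite{CS}, for $m>L$ each such expectation is a rational function of $m$ whose denominator divides $m^{2p+2}\prod_{|j|\le L}(m+j)^L$. Since $h$ is bounded,
\[
h(m)=\frac{P(1/m)}{\prod_{j=1}^L(1-j^2/m^2)^L}
\]
for a polynomial $P$ of degree at most $D=C_pq^2$. In particular $|P(1/m)|\le1$ for $m>L$.

Let $x_0=1/4D^2$. The points $1/m$ are $x_0^2$-dense in $[0,x_0]$. On this interval the Markov brothers' inequality gives $\sup|P|\le1+2D^2x_0\sup|P|$, so $\sup|P|\le2$.

For a fixed word $w\ne e$, the moments of the unnormalized trace of $U_w$ remain bounded as $m\to\infty$ \cite{MSS}. Every term of $h$ contains $2p$ normalized traces of nontrivial words. Hence $h(m)=O(m^{-2p})$, and $P$ vanishes to order $2p$ at zero. Applying the Markov brothers' inequality $2p$ times, we get $|P(x)|\le2(8D^4x)^{2p}$ on $[0,x_0]$. It follows that $h(N)\le C_p(q^8/N)^{2p}$, the case $N<4D^2$ being trivial. Since $\|Y\|^{2p}\le n\av{(Y^*Y)^p}$ and $p$ is arbitrary, the lemma follows.
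\end{proof}

\end{document}
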